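\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\spec}[3]{\par\smallskip\noindent #1\\
\textbf{Input:} #2\\ \textbf{Output:} #3\par\smallskip\noindent}

\title{Graph modification to minor-closed classes in linear time\\
with optimal dependence on the solution size}
\author{Claude}
\date{Autonomous unpublished manuscript}
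\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\cH$ be a proper minor-closed graph class and let $\cL$ be a
replacement action, that is, a rule saying how an induced subgraph may be
rewritten. \textsc{$\cL$-Replacement to $\cH$} asks whether an $n$-vertex graph
can be brought into $\cH$ by rewriting at most $k$ vertices. Morelle, Sau, and
Thilikos [ESA 2025] solved it in time $2^{\mathsf{poly}(k)}\cdot n^2$ for
hereditary actions. Even for vertex deletion, the best known bound is
$2^{O(k^{16})}\cdot n^2$ [Gorsky, Seweryn, and Wiederrecht, 2026]. We give a
deterministic algorithm running in time $2^{O(k^2)}\cdot n$ for every action,
hereditary or not, and show that the exponent $k^2$ is optimal when $\cL$ is given
by an oracle. For edge deletion, edge contraction, and vertex identification, the
time drops to $2^{O(k\log k)}\cdot n$. For \textsc{Vertex Deletion to $\cH$} it is
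$2^{O(k)}\cdot n$, which is optimal under the Exponential Time Hypothesis and is
new already for planar graphs. In particular, every minor-closed class can be
recognized in linear time.
\end{abstract}

\section{Introduction}

In a graph modification problem one asks whether a few local changes can move a
graph into a target class $\cH$. When $\cH$ is minor-closed, such problems are
typically fixed-parameter tractable in the number $k$ of changes. The remaining
question is how the running time depends on $k$ and on the number $n$ of vertices.

Most is known about vertex deletion. If $\cH$ excludes a planar graph, then time
$2^{O(k)}\cdot n^{O(1)}$ suffices~\cite{FLMS,Kim}. For planar graphs, Jansen,
Lokshtanov, and Saurabh~\cite{JLS} obtained $2^{O(k\log k)}\cdot n$, and for bounded
genus Kociumaka and Pilipczuk~\cite{KP} obtained $2^{O(k^2\log k)}\cdot n^{O(1)}$.
For arbitrary $\cH$, the work in~\cite{SST1,SST2,MSST} led to
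$2^{\mathsf{poly}(k)}\cdot n^2$, with a degree depending on $\cH$. Gorsky, Seweryn,
and Wiederrecht~\cite{GSW} recently improved this to $2^{O(k^{16})}\cdot n^2$ by means
of a polynomial homogeneous wall lemma. If the dependence on $k$ is ignored, the best
bound we know of is $n^{1+o(1)}$, by Korhonen, Pilipczuk, and Stamoulis~\cite{KPS},
and this is so even for $k=0$.

Replacement actions, introduced by Fomin, Golovach, and Thilikos~\cite{FGT}, describe
many modifications at once. Morelle, Sau, and Thilikos~\cite{MST} generalized them and
solved \textsc{$\cL$-Replacement to $\cH$} for hereditary $\cL$ in time
$2^{\mathsf{poly}(k)}\cdot n^2$, and in time $2^{O(k^9)}\cdot n^2$ for bounded genus.
As noted in~\cite{GSW}, the new wall lemma also speeds up their general algorithm.
They asked whether heredity can be dropped, and whether the dependence on $n$ can be
made almost linear while the dependence on $k$ stays reasonable.

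\subparagraph{Our results.}
We answer both questions affirmatively and improve all the bounds above for general
$\cH$, for bounded genus, and for planar graphs. For every proper minor-closed $\cH$ we
obtain the following running times.
\begin{itemize}
\item $2^{O(k^2)}\cdot n$ for every replacement action (Theorem~\ref{th:all}). No
algorithm with oracle access to the action achieves $2^{o(k^2)}\cdot n^{O(1)}$
(Theorem~\ref{th:lower}).
\item $2^{O(k\log k)}\cdot n$ for every concrete problem listed in~\cite{MST}
(Theorem~\ref{th:list}).
\item $2^{O(k)}\cdot n$ for vertex deletion and independent set deletion
(Theorem~\ref{th:vd}). Under the Exponential Time Hypothesis, vertex deletion has no
$2^{o(k)}\cdot n^{O(1)}$ algorithm when $\cH$ is infinite~\cite{Kom}.
\end{itemize}
The hidden constants depend on $\cH$. They come in part from well-quasi-ordering, and
we give no bound on them.

\subparagraph{Our techniques.}
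The algorithms of~\cite{SST2,MSST,MST} look for a vertex that is irrelevant wherever the
solution lies, which takes walls of height polynomial in $k$. Our algorithm only
handles walls of constant height, in places assumed to be free of the solution.

We group the vertices into larger and larger connected \emph{clusters}, each with
boundedly many neighbors. Single vertices called \emph{hubs} are exempt from the
degree bound. If the grouping stalls, then the solution contains hubs of large total
degree, and we branch. At each scale, the clusters hit by a solution form groups that
are far from each other. The main step shows that the ring of untouched clusters
around a group can be thinned, by deleting irrelevant edges, until it has a cut of
size linear in the size of the group. Partial solutions in the group are then compared
through this cut. For vertex deletion, those of size $j$ fall into only $2^{O(j)}$
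classes, rather than $2^{O(j\log j)}$, because the clusters fix the labels of the cut
vertices. Keeping one partial solution per class leaves most vertices unused. We then
halve the graph in linear time and recurse.

Several ideas come from earlier work. Lemma~\ref{lem:linear} is a variant of the theorem
of Baste, Sau, and Thilikos~\cite{BST} on representatives of linear size, and it rests
on their irrelevant vertex theorem. Dynamic programming over connected sets of parts in
a bounded-degree contraction sequence comes from twin-width~\cite{TW3,TW6}. Shrinking by
a constant factor and recursing follows~\cite{ACPS,Bod,JLS}, the greedy partition in
Section~\ref{sec:shrink} follows~\cite{HKNO}, and branching by degree is used
in~\cite{FLMS,Cao}. Our cut is close in spirit to the combing of
linkages~\cite{GST}, and our count to Catalan structures~\cite{DFT}.

\subparagraph{Organization.}
Section~\ref{sec:def} states the results and reduces them to one annotated problem.
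Section~\ref{sec:flat} extracts what we need from flat walls. Section~\ref{sec:algo}
presents the algorithm, assuming three ingredients that are proved in
Sections~\ref{sec:shrink}, \ref{sec:cluster}, and~\ref{sec:select}.
Section~\ref{sec:concl} lists open questions.

\section{The problem, the results, and their applications}\label{sec:def}

\subsection{Basic definitions}

Graphs are finite and simple. The \emph{detail} of a graph is the larger of its numbers
of vertices and edges. We fix a nonempty finite set $\cF$ of graphs and let $\cH$ be the
class of graphs with no minor in $\cF$. Let $h$ be the largest number of vertices, and
$\ell$ the largest detail, of a graph in $\cF$. Graphs in $\cH$ are $K_h$-minor-free.
Constants depend only on $\cF$, we assume $k\ge1$, and all algorithms are deterministic.
We use freely that a fixed minor can be detected in polynomial time~\cite{RS13}.

\begin{proposition}\label{prop:sparse}
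There is a constant $d$ such that the following hold for $K_h$-minor-free graphs $G$ on
$n\ge 1$ vertices.
\begin{enumerate}
\item[(a)] $G$ has at most $dn$ edges~\cite{Tho}.
\item[(b)] For $Y\subseteq V(G)$, pairwise disjoint connected sets in $G-Y$ have at most
$d(|Y|+1)$ distinct neighborhoods in $Y$ (contract them and apply~\cite{Gaj}).
\item[(c)] For each $\varepsilon>0$ there is $r$, independent of $G$, such that deleting
at most $\varepsilon n$ vertices leaves components of size at most $r$
(iterate~\cite{AST}).
\item[(d)] There are at most $d^n$ such graphs up to isomorphism~\cite{AFS}.
\end{enumerate}
\end{proposition}

If deleting $k$ vertices puts $G$ in $\cH$, then $G$ has at most $(d+k)n$ edges. All our
procedures, including recursive calls, reject denser graphs at once.

\subparagraph{Boundaries and contexts.}
Let $J$ be a graph with a \emph{boundary} $B\subseteq V(J)$. Its \emph{interior} is
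$V(J)\setminus B$. A \emph{context} is a graph $R$ with a map
$\psi\colon B\to V(R)\cup\{\bot\}$. The graph $J[R,\psi]$ is the disjoint union of $J-B$
and $R$, plus an edge $v\psi(b)$ for each edge $vb$ of $J$ with $v\notin B$, $b\in B$,
and $\psi(b)\ne\bot$. So a context may delete or identify boundary vertices, and it
supplies the edges between them. We write $J\equiv_B J'$, and say that $J$ and $J'$ are
\emph{equivalent}, if $J[R,\psi]\in\cH\Leftrightarrow J'[R,\psi]\in\cH$ for all contexts.

A \emph{$B$-minor} of $J$ is obtained by deleting interior vertices, deleting edges with
an interior end, and contracting edges with two interior ends. It has the same edges
inside $B$ as $J$. We call $(J,B)$ a \emph{part} of $G$ if $J$ is a subgraph of $G$
containing all edges of $G$ incident with its interior. For $U\subseteq V(G)$, the part
$G\langle U\rangle$ has interior $U$, boundary $N(U)$, and the edges with an end in $U$.

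\begin{observation}\label{obs:eq}
(i) If $J'$ is a $B$-minor of $J$ and $J'\equiv_B J$, then every graph between them in
the $B$-minor order is equivalent to both.
(ii) Replacing a part of $G$ by an equivalent one preserves membership in $\cH$. It also
preserves the $\equiv_B$-class of $G$ for each $B$ disjoint from the interior of the part.
(iii) For each finite $B$, the relation $\equiv_B$ has finitely many classes.
\end{observation}
\begin{proof}
For (i), $J'[R,\psi]$ is a minor of $J[R,\psi]$. For (ii), a context for $G$ together with
the rest of $G$ is a context for the part. For (iii), a context deletes and identifies
boundary vertices in one of finitely many ways and then glues on a graph, and containment
of a fixed minor has finite index under gluing (see~\cite{BST}).
\end{proof}

\subsection{The problem and the main results}

A \emph{replacement action} $\cL$ assigns to each graph $H_1$ a nonempty set of pairs
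$(H_2,\phi)$, where $H_2$ is a graph and $\phi\colon V(H_1)\to V(H_2)\cup\{\bot\}$ has
$V(H_2)$ in its image. It is \emph{hereditary} if allowed pairs remain allowed when
restricted to induced subgraphs of $H_1$. Vertex orders serve only as bookkeeping
in~\cite{MST}, and we take $\cL$ to be invariant under isomorphism. We access it through
membership queries of unit cost.

Given $G$ and $k$, \textsc{$\cL$-Replacement to $\cH$} asks for a set $S$ of at most $k$
vertices and a pair $(H_2,\phi)\in\cL(G[S])$ with $G[H_2,\phi]\in\cH$, where $S$ is the
boundary of $G$. The \emph{annotated} version also prescribes a subset of $S$ and the
restriction of $(H_2,\phi)$ to it. Our algorithms return a solution if there is one.

\begin{theorem}\label{th:all}
For every replacement action $\cL$, \textsc{$\cL$-Replacement to $\cH$} and its annotated
version can be solved in time $2^{O(k^2)}\cdot n$.
\end{theorem}

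\begin{theorem}\label{th:vd}
\textsc{Vertex Deletion to $\cH$} and \textsc{Independent Set Deletion to $\cH$} can be
solved in time $2^{O(k)}\cdot n$. Membership in $\cH$ can be decided in time $O(n)$.
\end{theorem}

\begin{theorem}\label{th:list}
For each of the following operations, modification to $\cH$ with solution size $k$ can be
solved in time $2^{O(k\log k)}\cdot n$: deleting edges, an (induced) matching, or the edges
of an induced star; contracting edges or an (induced) matching; identifying vertices;
complementing an induced subgraph.
\end{theorem}

\begin{theorem}\label{th:lower}
Let $\cH$ be the class of forests. No deterministic algorithm with oracle access to $\cL$
solves \textsc{$\cL$-Replacement to $\cH$} for all hereditary $\cL$ in time
$2^{o(k^2)}\cdot n^{O(1)}$.
\end{theorem}

The upper bounds follow from one problem, which we call \textsc{Role Assignment}. An
instance has a graph $G$, a set $Z\subseteq V(G)$ of \emph{anchors}, and a nonempty set
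$\Lambda$ of \emph{roles}. Each role $\lambda$ has a \emph{list} contained in
$V(G)\setminus Z$, a \emph{quota}, and a \emph{target} $\phi(\lambda)\in Z\cup\{\bot\}$.
Each pair of roles, equal or not, has a \emph{constraint}: edge, non-edge, or free. The
parameter $k$ bounds $|Z|$, $|\Lambda|$, and the sum of the quotas.

An \emph{assignment} is a map $\sigma\colon S\to\Lambda$ with $S\subseteq V(G)\setminus Z$.
The graph $G^\sigma$ is $G-S$ plus an edge $\phi(\sigma(u))v$ for each edge $uv$ of $G$
with $u\in S$, $v\notin S\cup Z$, and $\phi(\sigma(u))\neq\bot$. We call $\sigma$ a
\emph{solution} if each vertex of $S$ is in the list of its role, each role is used
exactly its quota of times, any two vertices of $S$ obey in $G$ the constraint of their
roles, and $G^\sigma\in\cH$.

Note that $G-S\subseteq G^\sigma$, and that $(G^\tau)^\sigma=G^{\tau\cup\sigma}$ for
disjoint domains. To \emph{fix} an assignment $\tau$, we reject if it violates a list,
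quota, or constraint. Otherwise we pass to $G^\tau$, lower the quotas, and remove from the
lists the vertices that would violate a constraint with $\tau$. The solutions of the new
instance correspond to the solutions extending $\tau$.

\begin{theorem}\label{th:role}
\textsc{Role Assignment} can be solved in time $(2|\Lambda|)^{O(k)}\cdot n$.
\end{theorem}

\subsection{Consequences for particular actions}

\begin{proof}[Proof of Theorem~\ref{th:vd}]
Use no anchors and one role with target $\bot$, and try each quota up to $k$. The
constraint is free for vertex deletion and non-edge for independent set deletion. Quota
$0$ tests membership.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}]
The case $S=\emptyset$ is a membership test. Otherwise enumerate the $2^{O(k^2)}$ triples
$(H_1,H_2,\phi)$ with $V(H_1)=\{1,\dots,k'\}$, $k'\le k$, and $(H_2,\phi)\in\cL(H_1)$. Add
to $G$ a disjoint copy of $H_2$, whose vertices are the anchors. The roles are the vertices
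of $H_1$, with quota one, targets given by $\phi$, and constraints given by the edges and
non-edges of $H_1$. Apply Theorem~\ref{th:role}. In the annotated version, also guess the
roles of the prescribed vertices, check the prescribed restriction, and make the lists of
these roles singletons.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:list}]
We proceed in the same way, with fewer guesses. At most $2k$ vertices are affected. Since
$H_2$ must be in $\cH$, it has $O(k)$ edges, so there are $2^{O(k\log k)}$ choices of
$(H_2,\phi)$. For the deletion problems, $H_1$ is $H_2$ plus at most $k$ guessed edges. For
complementation, $H_1$ is the complement of $H_2$. For identification, we demand a non-edge
between roles whose targets are distinct and nonadjacent, and leave the other pairs free.
The true outcome is then a subgraph of the tested graph, with equality for the right guess.
For contraction, we also guess the contracted edges, whose components must be the fibers of
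$\phi$, and demand that they be present. For an induced matching, all other pairs must be
non-edges.
\end{proof}

If $\cH$ is closed under subdividing edges, as for graphs embeddable in a fixed surface,
then edge deletion takes only time $2^{O(k)}\cdot n$. Subdivide every edge once and use one
role whose list consists of the new vertices.

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Let $k=2t$ with $t\ge2$. Take $t$ disjoint triangles, with a vertex $x_i$ in the $i$-th
one, and $t$ further disjoint cycles of length $2^t$. On each of these cycles, let every
subset of $\{x_1,\dots,x_t\}$ be the neighborhood, in this set, of one vertex. The
resulting graph $G$ has $2^{O(k)}$ vertices and $k$ disjoint cycles.

Let $\cL_0$ allow the deletion of fewer than $k$ vertices of $H_1$, with no other change.
For a bipartite graph $Q$ with two sides of size $t$, let $\cL_Q$ also allow the deletion
of all vertices when $H_1\cong Q$. These actions are hereditary. The instance $(G,k)$ is
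negative for $\cL_0$. It is positive for $\cL_Q$: delete all $x_i$ and a suitable vertex of
each long cycle. So an algorithm run with $\cL_0$ must query each of at least
$2^{t^2}/(2t)!$ isomorphism classes.
\end{proof}

\section{Flat walls}\label{sec:flat}

Only Lemma~\ref{lem:cycle} is used outside this section. We follow the terminology of Sau,
Stamoulis, and Thilikos~\cite{SST3}, also given in full in~\cite[Sections 3 and 5]{MST},
and recall the properties we need.

A \emph{flatness pair} of $G$ is a wall $W$ with a certificate of flatness. It determines a
connected subgraph containing $W$, the \emph{compass}, in which only vertices of the
perimeter of $W$ have outside neighbors. The compass is divided into \emph{flaps}, and each
brick or subwall has an \emph{influence}, which is a set of flaps. For a subwall $W'$, a
\emph{tilt} is a flatness pair whose wall has the same interior as $W'$ and whose compass
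lies in the influence of $W'$. A tilt can be computed in linear time. Being \emph{regular}
and being \emph{tight} depend only on the wall and on the certificate within the compass.

For a flatness pair of $G-A$, an \emph{augmented flap} is a flap together with $A$ and the
edges from $A$ to the flap and to $A$. Its boundary consists of $A$ and the at most three
base vertices of the flap. Its \emph{$i$-folio} is its set of boundaried topological minors
of detail at most $i$. The pair is \emph{$i$-homogeneous} with respect to $A$ if the
influence of every internal brick gives the same set of $i$-folios.

The \emph{canonical partition} of $W$ splits it into connected \emph{internal bags} and an
\emph{external bag} containing the perimeter. It is extended to $G$ by adding vertices, in
any order, to bags in which they have a neighbor. Vertices that cannot be added in this way
join the external bag.

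\begin{proposition}[\cite{DH,KTW,SST3}]\label{prop:flat}
There are constants $a,c_0$ with the following property. If $G$ is $K_h$-minor-free,
$r\geq3$ is odd, and $G_0\subseteq G$ has treewidth at least $c_0r$, then for some set $A$
of at most $a$ vertices, $G-A$ has a flatness pair of height $r$ whose wall has its
interior in $G_0$. For fixed $r$ it can be found in polynomial time.
\end{proposition}

\begin{proposition}[\cite{SST1}]\label{prop:pack}
There is a constant $c_1$ such that, in a flatness pair of height at least
$c_1r\sqrt q$, with $r\ge3$ odd, one can find in linear time $q$ subwalls of height $r$ with
the following property. In every extension of the canonical partition, their influences are
covered by the internal bags, and no internal bag meets two of them.
\end{proposition}

\begin{proposition}[\cite{SST2,SST3}]\label{prop:hom}
For all $a,i$ and odd $r\ge3$ there is $r'$ such that, given $|A|\le a$ and a flatness pair
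of $G-A$ of height $r'$, one can find in polynomial time a regular and tight flatness pair
of height $r$ that is $i$-homogeneous with respect to $A$ and whose compass lies in the
given one.
\end{proposition}

The cited algorithm assumes bounded treewidth only in order to compute folios quickly. For
fixed $a$ and $i$, folios can always be computed in polynomial time~\cite{RS13}.

\begin{proposition}[\cite{BST}, as stated in \cite{SST1,MST}]\label{prop:irr}
For all $a,\ell$ there is $r$ with the following property. Let $|A|\le a$, and take a
regular and tight flatness pair of $G-A$ of height at least $r$ that is
$(a+\ell+3)$-homogeneous with respect to $A$. If $Y$ is the vertex set of the compass of a
tilt of its central $5$-subwall, then $G$ and $G-Y$ have the same minors of detail at most
$\ell$.
\end{proposition}

\begin{lemma}\label{lem:cycle}
There are constants $a,c$ such that the following holds. Let $J$ be $K_h$-minor-free and
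let $J_0\subseteq J$ have treewidth at least $c\sqrt q$. Then there are a set $A$ of at most
$a$ vertices, disjoint connected subgraphs $K^1,\dots,K^q$ of $J-A$ that all meet $J_0$, and
cycles $C^i\subseteq K^i$ such that
\begin{enumerate}
\item[(i)] every connected subgraph of $J-A-V(J_0)$ meets at most one $K^i$, and
\item[(ii)] if $B\cap V(K^i)=\emptyset$ and $e\in E(C^i)$, then $J\equiv_B J-e$.
\end{enumerate}
For fixed $q$ they can be found in polynomial time.
\end{lemma}
\begin{proof}
Propositions~\ref{prop:flat} and~\ref{prop:pack} give $A$, a flatness pair of $J-A$ with
wall $W$, and $q$ subwalls of large constant height. Let $K^i$ be the compass of a tilt of
the $i$-th subwall. These compasses are disjoint, avoid the perimeter of $W$, and meet $J_0$.

Let $U$ be a connected subgraph of $J-A-V(J_0)$ meeting $K^i$. It can meet $W$ only in the
perimeter. Let $U'$ be a component of $J-A-V(W)$ containing a vertex of $U\cap K^i$. If $U'$
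had a neighbor on the perimeter, we could place $U'$ in the external bag, contrary to
Proposition~\ref{prop:pack}. Hence $U\subseteq U'$. We can place $U'$ in a single bag, so
it meets no other $K^{i'}$. This proves (i).

Apply Proposition~\ref{prop:pack} with $q=1$ inside $K^i$ and take a tilt. Its compass
avoids the perimeter of the wall of $K^i$, so all its neighbors in $J-A$ lie in $K^i$. Put
$\ell_1=a+\ell+3$. Apply Proposition~\ref{prop:hom} to this tilt, in the graph $J$ without
the edges inside $A$. We get an $(\ell_1+a)$-homogeneous pair of the height required by
Proposition~\ref{prop:irr}. Let $K$ be its compass, define $Y$ as in that proposition, and
let $C^i$ be a cycle of $J[Y]$.

Suppose that $B$ avoids $K^i$, and let $J^*=J[R,\psi]$ for some context. Put
$A^*=(A\setminus B)\cup(\psi(A\cap B)\setminus\{\bot\})$. No vertex of $B\setminus A$ lies
in $K$ or has a neighbor there. Hence our pair is also a regular and tight flatness pair of
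$J^*-A^*$ with compass $K$. Every new augmented flap arises from the old one by the same
operation: delete and identify vertices of $A$ as $\psi$ prescribes, and add the edges of
$J^*[A^*]$.

The new $\ell_1$-folio is determined by the old $(\ell_1+a)$-folio. Indeed, applying the
operation to an old topological minor gives a new one. Conversely, the paths of a new
topological minor, other than edges inside $A^*$, lift to an old one with at most $a$ more
vertices. So the pair is $\ell_1$-homogeneous with respect to $A^*$. By
Proposition~\ref{prop:irr}, $J^*\in\cH$ if and only if $J^*-Y\in\cH$. Since
$J^*-Y\subseteq J^*-e\subseteq J^*$, we get (ii).
\end{proof}

\section{The algorithm}\label{sec:algo}

\subsection{Main ingredients}

The first two ingredients involve a small constant $\gamma>0$. Both remain true when
$\gamma$ is decreased, so we use one value for both. The first shrinks a graph away from a
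set of terminals and is proved in Section~\ref{sec:shrink}. A forest in a graph
\emph{partitions} a vertex set according to its components.

\begin{lemma}\label{lem:shrink}
There is a linear-time algorithm with the following specification.
\spec{{\tt Shrink}$(G,T,P)$}{A graph $G$, a set $T\subseteq V(G)$, and a forest
$P\subseteq E(G)$.}{A graph $G'$ and a forest in $G'$ that partitions $T$ as $P$ does. The
graph $G'$ is obtained by replacing parts $G\langle U\rangle$ by equivalent $N(U)$-minors,
for disjoint and pairwise nonadjacent sets $U\subseteq V(G)\setminus T$ of bounded size.}
If $n\ge1/\gamma$ and some set $S$ with $G-S$ $K_h$-minor-free satisfies
$|T|+|N[S]|\le\gamma n$, then $|V(G')|\le n/2$.
\end{lemma}

Iterating with $S=\emptyset$ gives the following.

\begin{corollary}\label{cor:small}
Given $G,T,P$ with $G$ $K_h$-minor-free, one can compute in polynomial time a $T$-minor
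$M\equiv_T G$ with $O(|T|+1)$ vertices and edges, and a forest in $M$ that partitions $T$
as $P$ does.
\end{corollary}

Let $d_1=8(d+1)$, and let $D$ be a large constant fixed in Section~\ref{sec:cluster}. A
\emph{clustering} of $(G,X)$, where $X\subseteq V(G)$, is a partition of $V(G)$ into
\emph{nodes}. Each node is declared to be a \emph{cluster} or a \emph{hub}. Hubs are single
vertices, and all vertices of $X$ are hubs. Two nodes are adjacent if an edge joins them,
and degrees of nodes refer to this \emph{quotient graph}. We require that
\begin{enumerate}
\item[(C1)] every cluster has degree at most $D$, and
\item[(C2)] a disconnected cluster has degree at most $d_1$, all its neighbors are hubs, and
each of its components is adjacent to all of them.
\end{enumerate}
By (C2), the quotient graph minus the nodes meeting a set $S$ is a minor of $G-S$. Write
$w(S)$ for the sum of the degrees of the hubs in $S$. The second ingredient is proved in
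Section~\ref{sec:cluster}.

\begin{lemma}\label{lem:coarsen}
There is a linear-time algorithm with the following specification.
\spec{{\tt Coarsen}}{A clustering of $(G,X)$ with $\nu$ nodes.}{A clustering of $(G,X)$ in
which every node is an old node or a cluster made of at most $D$ old nodes.}
If $\nu\geq1/\gamma$ and some set $S$ with $G-S$ $K_h$-minor-free satisfies
$|X|+|S|+w(S)\le\gamma\nu$, then the output has at most $(1-\gamma)\nu$ nodes.
\end{lemma}

Distances between clusters are measured in the quotient graph \emph{without the hubs}. Let
$\rho$ be a constant fixed in Section~\ref{sec:select}, and link two clusters if their
distance is at most $2\rho$. A \emph{group} is a nonempty set of clusters that is connected
under these links. By (C1), each cluster lies in $2^{O(k)}$ groups of size at most $k$. The
\emph{groups of an assignment} are the maximal groups among the clusters meeting its domain.
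An assignment is of \emph{shape} $(\cA,j)$ if its domain has $j$ vertices, lies in the
clusters of $\cA$, and meets each of them.

A \emph{modulator} of an instance is a set $X\supseteq Z$ such that $G-X$ is
$K_h$-minor-free. The third ingredient is proved in Section~\ref{sec:select}.

\begin{lemma}\label{lem:select}
There are $\mu=(2|\Lambda|)^{O(1)}$, with $\mu\ge2|\Lambda|$, and an algorithm with the
following specification.
\spec{{\tt Select}$(\cA,j,\cS)$}{Access to an instance with a modulator $X$ disjoint from
the lists, and to a clustering of $(G,X)$ with clusters of size at most $s$; a group $\cA$,
an integer $j\le k$, and a family $\cS$ of assignments of shape $(\cA,j)$.}{A family
$\cS'\subseteq\cS$ of size at most $\mu^j$ with the following property. If $\cA$ is a group
of a solution whose restriction to $\cA$ is in $\cS$, then replacing this restriction by
some member of $\cS'$ gives a solution.}
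The running time is polynomial in $|\cS|$, $s$, and $\mu^k$.
\end{lemma}

When {\tt Shrink} or {\tt Coarsen} fails to make progress, we branch using the next lemma.

\begin{lemma}\label{lem:branch}
Let the vertices have nonnegative weights, sorted as $w_1\ge\dots\ge w_n$, with $w_1>0$. If
$S$ carries at least a fraction $\theta>0$ of the total weight, then for some
$1\le j\le|S|$ it contains $j$ of the first $\lfloor j/\theta\rfloor$ vertices.
\end{lemma}
\begin{proof}
Put $w_{n+1}=0$, and let $s_i$ count the vertices of $S$ among the first $i$. The weight of
$S$ is $\sum_i(w_i-w_{i+1})s_i$ and the total weight is $\sum_i(w_i-w_{i+1})i$. So
$s_i\ge\theta i$ for some $i$. Take $j=s_i$.
\end{proof}

\subsection{Instances with a small modulator}

\begin{lemma}\label{lem:mod}
Given a modulator $X$ of size $O(k)$, \textsc{Role Assignment} can be solved in time
$\mu^{O(k)}\cdot n$.
\end{lemma}
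\begin{proof}
We try the $(|\Lambda|+1)^{|X|}$ possible restrictions of a solution to $X$, fix each, and
remove $X$ from the lists. We then run the following recursive procedure. Throughout, $X$
remains a modulator, and we keep the values of $k$, of $\nu_0=4(|X|+k)/\gamma$, and of a
number $t=O(k\log\mu)$ chosen in Step~4.

\subparagraph{Step 1 (building clusterings).}
At level $0$, every vertex is a hub. Apply {\tt Coarsen} repeatedly to get levels
$1,2,\dots$, and stop when there are at most $\nu_0$ nodes or level $t$ is reached. If an
application fails to reduce the number of nodes by the factor $1-\gamma$, go to Step~5. All
clusters have size at most $D^t=\mu^{O(k)}$.

\subparagraph{Step 2 (selecting partial solutions).}
For each level $i$ and each shape $(\cA,j)$ at that level with $j\le k$, we compute a family
$\cR_i(\cA,j)$ of at most $\mu^j$ assignments. An assignment is \emph{$i$-normal} if its
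restriction to each of its groups at level $i$ lies in the corresponding family. Every
assignment is $0$-normal.

For a shape $(\cA,j)$ at level $i+1$, let $\cS$ consist of all $i$-normal assignments of
that shape. The clusters of $\cA$ contain at most $Dj$ nodes of level $i$. We list $\cS$ by
choosing which of these nodes are hit, how many vertices each resulting group receives, a
member of the family of each group, and a role for each chosen hub. There are at most
$2^{Dj}2^j\mu^j$ choices. Put $\cR_{i+1}(\cA,j)={\tt Select}(\cA,j,\cS)$. This step takes
total time $\mu^{O(k)}n$.

\begin{claim}\label{cl:normal}
If there is a solution, then there is an $i$-normal solution for every level $i$.
\end{claim}
\begin{proof}
Take an $i$-normal solution. Coarsening does not increase distances between clusters, so
each of its groups at level $i$ lies within one of its groups at level $i+1$. Its
restrictions to the latter groups are therefore $i$-normal. Replace them one after another,
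using Lemma~\ref{lem:select}. A replacement keeps the set of clusters that are hit and
changes nothing outside its group. The result is an $(i+1)$-normal solution.
\end{proof}

\subparagraph{Step 3 (few nodes).}
If the last level has at most $\nu_0$ nodes, then $n\le\nu_0D^t=\mu^{O(k)}$. List the
$\mu^{O(k)}$ normal assignments with at most $k$ vertices as in Step~2, test each in
polynomial time, and return the answer.

\subparagraph{Step 4 (shrinking case).}
Otherwise we have reached level $t$, and $n>\nu_0$. Let $T$ consist of the hubs of level $t$
and the domains of all members of the families $\cR_t(\cA,j)$. Then $X\subseteq T$ and
$|T|\le(1-\gamma)^t n\cdot\mu^{O(k)}$, where the last factor does not depend on $t$. We
choose $t=O(k\log\mu)$ so that $|T|\le\gamma n/2$.

By Claim~\ref{cl:normal}, we may restrict all lists to $T$. Compute
$G'={\tt Shrink}(G,T,\emptyset)$. We have $G'\equiv_T G$ and $G'[T]=G[T]$. An assignment
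with domain in $T$ acts on $G$ and $G'$ as the same context, so the two instances have the
same solutions. If $|V(G')|\le n/2$, recurse on $G'$. Otherwise go to Step~5.

\subparagraph{Step 5 (branching case).}
Let $S$ be the domain of any solution, so that $G-S$ is $K_h$-minor-free.

If we come from Step~1, with $\nu>\nu_0$ nodes, then Lemma~\ref{lem:coarsen} gives
$w(S)\ge\gamma\nu/2$. The quotient graph has at most $d\nu+Dk+w(S)=O(w(S))$ edges. We weight
each hub by its degree and all other vertices by zero.

If we come from Step~4, then Lemma~\ref{lem:shrink} gives $|N[S]|>\gamma n/2$, so the
degrees in $G$ of the vertices of $S$ sum to at least $\gamma n/4$. At most $dn$ edges avoid
$S$. We weight each vertex by its degree in $G$.

In both cases $S$ carries at least a constant fraction $\theta$ of a positive total weight.
Let $k'$ be the current sum of the quotas. For each $1\le j\le k'$, try every assignment of
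$j$ of the first $\lfloor j/\theta\rfloor$ vertices, fix it, and recurse. If no branch
succeeds, reject. This is correct by Lemma~\ref{lem:branch}.

\subparagraph{Running time.}
One call, without its recursive calls, takes time $A n$ with $A=\mu^{O(k)}$. With
$b=2^{1/\theta}|\Lambda|$, the total time satisfies
\begin{equation}\label{eq:rec}
\mathsf T(n,k')\le An+\max\Big\{\mathsf T(n/2,k'),\
\sum_{j=1}^{k'}b^j\,\mathsf T(n,k'-j)\Big\}.
\end{equation}
Induction gives $\mathsf T(n,k')\le2(3b)^{k'}An=\mu^{O(k)}n$.
\end{proof}

\subsection{Finding a modulator: proof of Theorem~\ref{th:role}}

We first solve vertex deletion with a budget $k'\le k$ in time $2^{O(k)}n$, by recursion.
It suffices to find a set $X$ of size $O(k)$ with $G-X\in\cH$, since Lemma~\ref{lem:mod}
with one role then finishes the job. If $n\le4k/\gamma$, take $X=V(G)$. Otherwise compute
$G'={\tt Shrink}(G,\emptyset,\emptyset)$.

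If $|V(G')|>n/2$, then the degrees in any solution sum to at least $\gamma n/2$. We branch
as in Step~5, deleting the chosen vertices.

If $|V(G')|\le n/2$, solve $(G',k')$ recursively. As $G'$ is a minor of $G$, a negative
answer carries over to $G$. Given a solution $X'$ for $G'$, let $X$ consist of the vertices
of $X'$ outside the replaced interiors and of all sets $U$ whose new interior meets $X'$.
Then $|X|=O(k)$. Delete from $G'$ the set $X'$ and these new interiors. The result is in
$\cH$, and undoing the other replacements turns it into $G-X$. Since contexts may delete
boundary vertices, $G-X\in\cH$.

The running time obeys~\eqref{eq:rec} with $A=2^{O(k)}$ and $b=O(1)$. Finally, given an
instance of \textsc{Role Assignment}, run this algorithm with budget $k$. If it rejects,
there is no solution. Otherwise its output, together with $Z$, is a modulator of size at
most $2k$, and Lemma~\ref{lem:mod} applies. \qed

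\section{Shrinking the graph}\label{sec:shrink}

A \emph{piece} is a triple $(J,B,P)$, where $B$ is an independent boundary of $J$ and
$P\subseteq E(J)$ is a forest. Its \emph{type} consists of the $\equiv_B$-class of $J$ and
the partition of $B$ given by $P$. It is \emph{irreducible} if no proper $B$-minor of $J$
has a forest that gives the same type. If a part of a piece is replaced by one of the same
type, then the marked edges still form a forest and the type of the whole piece is unchanged.
Hence the parts of an irreducible piece are irreducible.

\begin{lemma}\label{lem:linear}
There is a constant $c_2$ such that every irreducible $K_h$-minor-free piece has at most
$c_2(|B|+1)$ interior vertices.
\end{lemma}
\begin{proof}
Let $f(b)$ be the supremum of the number of interior vertices over such pieces with
$|B|\le b$. Color each interior vertex by its neighborhood in $B$. The $B$-minor order
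becomes the colorful minor order, which is a well-quasi-order for a fixed set of
colors~\cite{RS23,PTW}. The graphs of the irreducible pieces of one type form an antichain,
and there are finitely many types. So $f(b)$ is finite.

An irreducible piece with $|B|\le b$ has treewidth less than $c\sqrt{b+1}$. Otherwise
Lemma~\ref{lem:cycle}, with $q=b+1$, gives some $K^i$ avoiding $B$. The cycle $C^i$ has an
edge outside $P$, and deleting it preserves the type.

So there is a separation of order at most $s=c\sqrt{b+1}+1$ with at most $2b/3$ boundary
vertices strictly on each side. The interior vertices strictly on each side form an
irreducible part. Therefore
\[ f(b)\le f(b_1+s)+f(b_2+s)+s \]
for some $b_1+b_2=b$ with $b/3\le b_1,b_2\le2b/3$, where arguments are rounded down. Choose
$\beta$ so that $s\le\beta\sqrt b/10$ for $b\ge1$, then $b_0$ large, and then
$c_2\ge\max\{1,f(b_0)\}$. We show $f(b)\le c_2(b-\beta\sqrt b)$ for $b\ge b_0/4$. This is
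clear for $b\le b_0$. For larger $b$, induction and
$\sqrt{b_1}+\sqrt{b_2}\ge1.3\sqrt b$ bound the right side above by
$c_2(b+3s-1.3\beta\sqrt b)\le c_2(b-\beta\sqrt b)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shrink}]
Let $\varepsilon$ be small in terms of $c_2$ and $d$, and put $\Delta=2d/\varepsilon$. Take
$r\ge1/\varepsilon$ from Proposition~\ref{prop:sparse}(c) for $\varepsilon^2/\Delta$, and let
$\gamma\le\varepsilon^2/(r\Delta)$.

Remove $T$ and the vertices of degree greater than $\Delta$. While the remaining graph has a
connected set $U$ with $|U|\le r$ and at most $\varepsilon|U|$ neighbors, record $U$ as a
\emph{cell} and remove $U$ and these neighbors. Degrees are bounded, and only sets near a
removal need to be examined again, so this takes linear time. Let $G_1$ be the graph left at
the end, and let $Y$ be the set of vertices of $G$ in no cell. The cells are the components
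of $G-Y$.

Sort the cells by their neighborhoods in $G$, using radix sort. Pack cells with equal
neighborhoods into \emph{bundles} of size less than $2r$, so that at most one bundle per
neighborhood has size less than $r$. For each bundle $U$, replace $G\langle U\rangle$, with
its portion of $P$, by an irreducible $N(U)$-minor of the same type. Only finitely many
pieces can occur, so this is a lookup in a fixed table.

Now let $S$ be as in the statement. At most $\varepsilon n$ vertices outside $N[S]$ have
degree greater than $\Delta$. So we initially removed at most $2\varepsilon n$ vertices, and
later at most $\varepsilon n$ neighbors of cells. By Proposition~\ref{prop:sparse}(c) for
$G_1-S$, there is a set $Y_1$ of at most $2\varepsilon^2n/\Delta$ vertices such that the
components of $G_1-Y_1$ have size at most $r$. None of them qualified as a cell, so
\[ \varepsilon(|V(G_1)|-|Y_1|)\le\Delta|Y_1|\le 2\varepsilon^2n. \]
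Thus $|V(G_1)|\le4\varepsilon n$ and $|Y|\le7\varepsilon n$.

The bundles meeting $N[S]$ contain at most $2r\gamma n\le2\varepsilon n$ vertices. The other
bundles lie in $G-S$ together with their neighborhoods. By Proposition~\ref{prop:sparse}(b),
their number is at most $n/r+d(|Y|+1)$. Contracting one cell of each and applying
Proposition~\ref{prop:sparse}(a), we get $\sum_U(|N(U)|+1)\le 30d^2\varepsilon n$ over these
bundles. Lemma~\ref{lem:linear} now gives
$|V(G')|\le9\varepsilon n+30c_2d^2\varepsilon n\le n/2$.
\end{proof}

\section{Coarsening a clustering}\label{sec:cluster}

This section proves Lemma~\ref{lem:coarsen}. Let $\delta\ge d_1$ be large in terms of $d$,
put $D=4\delta^2$, and let $\gamma$ be small in terms of $D$. A node is \emph{low} if it is
not in $X$ and has degree at most $\delta$. Otherwise it is \emph{high}. Disconnected
clusters are low. A \emph{move} is a set of nodes of one of two kinds:
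\begin{enumerate}
\item[(M1)] two adjacent low nodes, with all disconnected clusters adjacent to either;
\item[(M2)] $d_1$ low nodes with the same neighborhood $N$, where $N$ consists of at most
$d_1$ high nodes, together with one cluster of $N$ if $N$ contains a cluster.
\end{enumerate}
We greedily choose a maximal family of disjoint moves and merge each move into a cluster.
After sorting the neighborhoods, this takes linear time. Each move has between $2$ and $D$
nodes.

\subparagraph{The result is a clustering.}
By (C2), a move (M1) gives a connected cluster, and its degree is at most
$2\delta+2\delta d_1\le D$. Consider a move (M2) containing a cluster $Q\in N$. Then $Q$ is
connected because it is high, and the other nodes are connected because they are adjacent to
a cluster. The merged cluster is connected and its degree is at most
$\deg(Q)-d_1+(d_1-1)\le D$. If $N$ consists of hubs, then every component of the merged
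cluster has neighborhood $N$. High hubs belong to no move, so (C2) holds for this cluster.

The degree of an unmerged node does not increase. No neighbor of an unmerged disconnected
cluster is merged. Indeed, a move (M1) containing such a neighbor would contain the cluster,
and the hubs in a move (M2) have no low neighbors.

\subparagraph{There are many moves.}
Let $S$ be as in the statement, and suppose that fewer than $\gamma\nu$ moves were chosen.
The quotient graph has at most $d\nu+D|S|+w(S)\le(d+1)\nu$ edges. Exclude the following
nodes:
\begin{itemize}
\item the at most $\nu/4$ nodes of degree greater than $d_1$;
\item the nodes of $X$, the nodes meeting $S$, and the neighbors of nodes meeting $S$;
\item the nodes in chosen moves, their neighbors, and the neighbors of their low neighbors.
\end{itemize}
Nodes in moves have degree at most $D$, so the last two items cover at most $4D^3\gamma\nu$
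nodes. At least $\nu/2$ nodes remain. None has a low neighbor, since we could otherwise add a
move (M1). There are at most $\nu'=2(d+1)\nu/\delta+\gamma\nu$ high nodes. Apply
Proposition~\ref{prop:sparse}(b) to the quotient graph minus the nodes meeting $S$. The
remaining nodes have at most $d(\nu'+1)\le\nu/(2d_1)$ distinct neighborhoods. So $d_1$ of them
have the same neighborhood, and we can add a move (M2). This contradicts maximality. \qed

\section{Selecting partial solutions}\label{sec:select}

This section proves Lemma~\ref{lem:select}. Take $a,c$ from Lemma~\ref{lem:cycle}, choose an
integer $p$ with $p-1\ge c\sqrt{2pD^{a+3}}$, and put $\rho=2(p+a)$.

Let $\cN_i$ be the set of clusters at distance at most $i$ from $\cA$, and let $Y$ be the set
of hubs adjacent to $\cN_{2\rho}$. Since $|\cA|\le j$, both $\cN_{2\rho}$ and $Y$ have size
$O(j)$. The \emph{ring} is $\cN_{2\rho}\setminus\cA$. Its clusters are connected, by (C2).

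A \emph{completion} is an assignment whose domain avoids $Y$ and the clusters of
$\cN_{2\rho}$. A solution having $\cA$ as a group avoids the ring. So it can be written as
$\sigma_0\cup\tau\cup\alpha$, where $\sigma_0$ is a completion,
$\dom\tau\subseteq Y\setminus X$, and $\alpha$ is its restriction to $\cA$. There are
$(|\Lambda|+1)^{O(j)}$ choices of $\tau$. We select $(2|\Lambda|)^{O(j)}$ members of $\cS$
for each choice and output the union. From now on $\tau$ is fixed.

Call a vertex of $G^\tau$ \emph{outer} if it is in no cluster. Each cluster has at most $D$
outer neighbors. Consider the subgraph of $G^\tau$ formed by the ring and its edges to outer
vertices. It is a subgraph of every $G^{\sigma_0\cup\tau\cup\alpha}$. If it has a $K_h$-minor,
we discard $\tau$. All computations below concern only the $O(js)$ vertices in $\cN_{2\rho}$
and their incident edges.

\subsection{A small cut in the ring}

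Fix a spanning tree of every connected cluster of $\cN_{2\rho}$, and call its edges
\emph{protected}.

\begin{lemma}\label{lem:cut}
In time polynomial in $js$, one can find a graph $G_1$ and a vertex set $\Gamma$ such that:
\begin{enumerate}
\item[(a)] $G_1$ arises from $G^\tau$ by deleting unprotected edges with both ends in
clusters of $\cN_{2\rho}\setminus\cN_\rho$;
\item[(b)] $G_1^{\sigma_0\cup\alpha}\in\cH\Leftrightarrow
G^{\sigma_0\cup\tau\cup\alpha}\in\cH$ for all completions $\sigma_0$ and all $\alpha\in\cS$;
\item[(c)] $\Gamma$ lies in the clusters of $\cN_{2\rho}\setminus\cN_\rho$ and has $O(1)$
vertices in each;
\item[(d)] $\Gamma$ meets every path of $G_1$ without outer vertices from a cluster of
$\cN_\rho$ to a cluster outside $\cN_{2\rho}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Adjacency and distances between clusters always refer to the original clustering. A
\emph{middle} cluster is one at distance exactly $\rho+p+a$ from $\cA$. A \emph{patch} is a
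connected set of $p$ clusters that contains a middle cluster. Clusters within distance $a+1$
of a patch lie in the ring, and those within distance $a$ lie outside $\cN_\rho$.

Start with $G_1=G^\tau$. Suppose that some patch $\cQ$ induces in $G_1$ a graph $J_0$ of
treewidth at least $p-1$. Let $J$ consist of the clusters within distance $a+1$ of $\cQ$, the
edges of $G_1$ among their vertices, and their edges to outer vertices. Then $J$ is
$K_h$-minor-free, and its number of clusters and outer vertices is less than $q=2pD^{a+3}$.
Apply Lemma~\ref{lem:cycle} to $J$ and $J_0$.

For some $1\le i\le a+1$, the set $A$ avoids all clusters at distance exactly $i$ from $\cQ$.
Each of these clusters is connected by protected edges and avoids $J_0$, so it meets at most
one of $K^1,\dots,K^q$. The same holds for each outer vertex. Hence some $K^{i'}$ avoids all
these clusters and all outer vertices. As it is connected and meets $J_0$, it lies in the
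clusters at distance less than $i$ from $\cQ$.

Let $B$ consist of the outer vertices of $J$ and the vertices of the clusters at distance
$a+1$ from $\cQ$. Then $B$ avoids $K^{i'}$, and $(J,B)$ is a part of every
$G_1^{\sigma_0\cup\alpha}$. The cycle $C^{i'}$ has an unprotected edge, which we delete. This
preserves (a) and (b). We repeat until every patch induces treewidth less than $p-1$.

Let $Q$ be a middle cluster. Consider the paths of $G_1$ that go from $Q$ to a cluster at
distance $p-1$ from $Q$ and stay in clusters within that distance. Suppose that $pD^{2p}$ of
them are disjoint. Truncate each as soon as it has met $p$ clusters. These clusters form a
patch containing $Q$, and there are at most $D^{2p}$ such patches. So $p$ disjoint paths lie
in one patch, and each meets all its $p$ clusters. The unions of one path and one cluster are
connected and pairwise intersecting, and no set of fewer than $p$ vertices meets them all.
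They form a bramble of order $p$, so the patch induces treewidth at least $p-1$, a
contradiction.

By Menger's theorem, we can find a set $\Gamma_Q$ of fewer than $pD^{2p}$ vertices, within
distance $p-1$ of $Q$, that meets all these paths. Let $\Gamma$ be the union of the sets
$\Gamma_Q$. Property (c) follows from (C1). A path as in (d) visits a middle cluster $Q$ and
later reaches distance $p-1$ from $Q$, so it meets $\Gamma_Q$.
\end{proof}

\subsection{Signatures}

Delete $\Gamma$ and the outer vertices from $G_1$, and let $I$ be the vertex set of the
components that meet $\cA$. By (d), $I$ lies in the clusters of $\cN_{2\rho}$. Drop from
$\Gamma$ the vertices with no neighbor in $I$, and put $J=G_1[I\cup\Gamma]$. This is a
subgraph of $G-X$, so it is $K_h$-minor-free.

Suppose first that the clusters of $\cA$ are connected. Since $\cA$ is a group, the clusters
of $\cN_\rho$ induce a connected graph, which is intact by (a) and (c). So $J$ is connected.
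Let $P$ be the forest of protected edges in $J$, and call its components, including isolated
vertices, \emph{fragments}. A fragment that is not a whole cluster has a protected edge
leaving $J$, and so contains a vertex of $\Gamma$. Thus each cluster contains $O(1)$
fragments. The adjacency graph of the fragments is therefore connected, has bounded degree,
and has $O(j)$ vertices. For each two adjacent fragments, fix an edge of $J$ between them and
call it a \emph{connector}.

If $\cA$ contains a disconnected cluster, then by (C2) it has no other cluster, $I$ is that
cluster, and $\Gamma=\emptyset$. In this case we put $P=\emptyset$ and use no connectors.

Discard each $\alpha\in\cS$ that violates a list, or a constraint between one of its vertices
and a vertex of $\alpha\cup\tau$. For each remaining $\alpha$ we apply
Corollary~\ref{cor:small} twice.

\subparagraph{First reduction.}
Let $U=I\setminus\dom\alpha$. The graph $G_1^\alpha\langle U\rangle$ is a part of
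$G_1^{\sigma_0\cup\alpha}$ for every completion $\sigma_0$. If it has a $K_h$-minor, discard
$\alpha$. Its boundary lies in $\Gamma$, $Y$, and the targets used by $\tau$ and $\alpha$, so
it has size $O(j)$. Compute an equivalent minor, with the same boundary, that has $O(j)$
edges. Each edge of this minor at a boundary vertex is witnessed by one edge of the part.

Let $E_\alpha$ be the set of witnesses that are edges of $G_1$ between $U$ and outer vertices.
Let $G_\alpha$ be $G_1$ without the other edges between $U$ and outer vertices. The
corresponding part of $G_\alpha^\alpha$ lies between the minor and
$G_1^\alpha\langle U\rangle$. By Observation~\ref{obs:eq},
\begin{equation}\label{eq:first}
G_\alpha^{\sigma_0\cup\alpha}\in\cH\iff G_1^{\sigma_0\cup\alpha}\in\cH
\qquad\text{for every completion }\sigma_0.
\end{equation}

\subparagraph{Second reduction.}
Let $T_\alpha$ consist of $\Gamma$, $\dom\alpha$, the ends of the connectors, and the ends in
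$U$ of the edges of $E_\alpha$. We call these $O(j)$ vertices \emph{terminals}. Note that
$(J,T_\alpha)$ is a part of $G_\alpha$. Apply Corollary~\ref{cor:small} to $(J,T_\alpha,P)$,
obtaining a graph $M_\alpha$ and a forest $P_\alpha$.

Label each vertex of $\Gamma$ in $M_\alpha$ by its name. Label each other terminal by its set
of outer neighbors in $G_\alpha$, and by its role if it is in $\dom\alpha$. The
\emph{signature} of $\alpha$ is the isomorphism class of this labeled graph. Signatures can be
compared in time $2^{O(j)}$~\cite{BL}. We select one assignment for each signature. The next
two lemmas complete the proof of Lemma~\ref{lem:select}.

\begin{lemma}
If $\sigma_0\cup\tau\cup\alpha$ is a solution, with $\sigma_0$ a completion and
$\alpha\in\cS$, then neither $\tau$ nor $\alpha$ was discarded. If $\alpha'$ has the same
signature as $\alpha$, then $\sigma_0\cup\tau\cup\alpha'$ is a solution.
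\end{lemma}
\begin{proof}
The first statement follows from the discarding rules and Lemma~\ref{lem:cut}(b). The
assignments $\alpha$ and $\alpha'$ use the same multiset of roles, so the quotas are met. No
vertex of $\dom\sigma_0$ has a neighbor in a cluster of $\cA$. Hence the constraints between
$\sigma_0$ and $\alpha'$ hold, as they do for $\alpha$. The lists and the other constraints
involving $\alpha'$ were checked.

Let $\widehat G_\alpha$ be $G_\alpha$ with $J$ replaced by $M_\alpha$. Since
$\dom\alpha\subseteq T_\alpha$, the graphs $G_\alpha^{\sigma_0\cup\alpha}$ and
$\widehat G_\alpha^{\sigma_0\cup\alpha}$ arise from $J$ and $M_\alpha$ by the same context.
With~\eqref{eq:first} and Lemma~\ref{lem:cut}(b), this gives
\[ G^{\sigma_0\cup\tau\cup\alpha}\in\cH\iff\widehat G_\alpha^{\sigma_0\cup\alpha}\in\cH, \]
and likewise for $\alpha'$. Now $\widehat G_\alpha$ is built from $G_1-I$, which does not
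depend on $\alpha$, by attaching $M_\alpha$ as its labels prescribe. An isomorphism of the
labeled graphs therefore extends to an isomorphism
$\widehat G_\alpha\to\widehat G_{\alpha'}$ that fixes $G_1-I$ and carries $\alpha$ to
$\alpha'$. So the right side is the same for $\alpha$ and $\alpha'$.
\end{proof}

\begin{lemma}
There are at most $(2|\Lambda|)^{O(j)}$ signatures.
\end{lemma}
\begin{proof}
The graph $M_\alpha$ is $K_h$-minor-free and has $O(j)$ vertices and edges. By
Proposition~\ref{prop:sparse}(d), $O(j)$ bits describe it up to isomorphism, together with its
set of terminals. We show that $O(j)$ more bits determine the cluster of every terminal. This
is trivial if $\cA$ is a disconnected cluster.

Otherwise, independently of $\alpha$, fix a fragment that contains a terminal for every
$\alpha$. Any fragment will do: either it is the only one, or it contains an end of a
connector. Also fix a coloring of the fragments with $O(1)$ colors in which the neighbors of
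each fragment have distinct colors. Record the edges of $P_\alpha$, the connectors, the color
of the fragment of each terminal, and one terminal of the fixed fragment. Connectors join
terminals, so they are still present in $M_\alpha$.

Two terminals are in the same fragment exactly when they are in the same component of
$P_\alpha$. If the fragment at one end of a connector is known, then the color at the other
end identifies the fragment there. The fragments form a connected graph, so we recover the
fragment, and hence the cluster, of every terminal.

Given its cluster, the name of a vertex of $\Gamma$ takes $O(1)$ bits, by
Lemma~\ref{lem:cut}(c). A set of outer neighbors takes at most $D$ bits. The positions and
roles of the vertices of $\dom\alpha$ contribute a factor $2^{O(j)}|\Lambda|^j$.
\end{proof}

\section{Conclusion}\label{sec:concl}

Bounded modification to a proper minor-closed class takes linear time for every replacement
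action. The dependence on $k$ is tight for actions given by an oracle and, under the
Exponential Time Hypothesis, for vertex deletion. We do not know whether the factor $\log k$
in Theorem~\ref{th:list} is needed, for instance for edge contraction. In our algorithm it
comes only from guessing the modification and from the number of roles. It would also be
useful to have explicit bounds on the constants. Finally, Step~4 reduces instances to size
$2^{O(k)}$ for vertex deletion, after branching, and our method does not say whether a
polynomial kernel exists.

\end{document}
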